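\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Theorem}[subsubsection]{Theorem}
\newtheorem{Lemma}[subsubsection]{Lemma}
\newtheorem{Proposition}[subsubsection]{Proposition}
\newtheorem{Corollary}[subsubsection]{Corollary}
\newtheorem{Definition}[subsubsection]{Definition}
\newtheorem{Notation}[subsubsection]{Notation}
\newtheorem{Remark}[subsubsection]{Remark}
\newtheorem{step}{Step}[subsubsection]
\renewcommand{\thestep}{\arabic{step}}
\newtheorem{claim}{Claim}[subsubsection]
\newtheorem{IntroTheorem}{Theorem}
\renewcommand{\theIntroTheorem}{\Alph{IntroTheorem}}
\newtheorem{IntroCorollary}[IntroTheorem]{Corollary}
\numberwithin{equation}{subsubsection}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
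\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title[How many unknowns?]{How many unknowns does a Diophantine definition need?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the function field of a curve over $\bC$, $\bR$ or $\bQ_p$. We show that, for $e\ge n^2+2$, the set of sums of $n$ $e$-th powers in $K$ has no existential definition with fewer than $n$ quantifiers. In particular, $K$ has infinite existential rank and there is no universal Diophantine equation over $K$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a field and let $D\subset K^m$ be a \emph{Diophantine set}, i.e., the set of parameters for which some system of polynomial equations has a solution in $K$. A basic measure of the complexity of $D$ is the least number of unknowns in such a system. Over the natural numbers this measure is bounded: nine unknowns always suffice, and all Diophantine sets of natural numbers arise from one universal equation (\cite{Jon82}). The problem of deciding whether such a bound exists over a given field was taken up by Daans--Dittmann--Fehm (\cite{DDF21}) and by Pasten (\cite{Pas22}). They show that there is a bound over $\bQ$ if $\bZ$ is Diophantine in $\bQ$. Proofs of the latter statement have recently been announced; see the introduction of \cite{Exi26}.

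This article settles the problem for $\bC(t)$, and for the function field of any curve over $\bC$, $\bR$ or $\bQ_p$: there is no bound. As far as we know, no Diophantine set over $\bC(t)$ had been shown to need more than two unknowns. The usual source of large lower bounds is the incompressibility of varieties such as quadrics. It gives nothing here, since smooth projective rationally connected varieties over $\bC(t)$ always have points.

\subsection{Main results}

We first specify the invariant and the fields under consideration.

\subsubsection{Existential rank}

Following \cite{DDF21}, the \emph{existential rank} $\rk(D)$ of a Diophantine set $D\subset K^m$ is the least $r$ for which there is a constructible set $\Sigma\subset\bA^{m+r}_K$ with
\[
D=\{x\in K^m \mid (x,z)\in\Sigma(K)\text{ for some }z\in K^r\}.
\]
Thus a definition may use any number of equations and inequations, of any degree and with any coefficients in $K$. Only the unknowns are counted. The existential rank of $K$ is the supremum of the ranks of its Diophantine sets.

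\subsubsection{Function fields}

Throughout, $k$ is a field of characteristic $0$ and of infinite transcendence degree over $\bQ$. We fix a smooth projective geometrically connected curve $B$ of genus $g$ over $k$ and write $K=k(B)$. The field $k$ is \emph{large} if the $k$-points of any smooth irreducible $k$-variety are either absent or Zariski dense (\cite{Pop96}). Examples include $\bC$, $\bR$, $\bQ_p$ and fields of Laurent series.

\subsubsection{Lower bounds}

The set
\[
S_{n,e}:=\{y_1^e+\cdots+y_n^e\mid y_1,\ldots,y_n\in K\}\subset K
\]
has an evident definition with $n$ unknowns. For large $e$, this cannot be improved.

\begin{IntroTheorem}[Theorem~\ref{thm:powers}]\label{intro:powers}
If $k$ is large, $n\ge1$ and $e\ge n^2+2$, then $\rk(S_{n,e})=n$.
\end{IntroTheorem}

Some condition on $e$ is needed, because every element of $\bC(t)$ is a sum of $e$ $e$-th powers. When $k$ is algebraically closed, this kind of collapse is the only way to save an unknown. Call a nonconstant polynomial $h\in K[Y_1,\ldots,Y_n]$ \emph{smooth at infinity} if the partial derivatives of its top degree part have no common zero in $\overline K{}^n\setminus\{0\}$.

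\begin{IntroTheorem}[Theorem~\ref{thm:values}]\label{intro:values}
Let $k$ be algebraically closed and let $h\in K[Y_1,\ldots,Y_n]$ be smooth at infinity. Then every subset of $K$ of rank less than $n$ which contains $h(K^n)$ is cofinite. If $h(K^n)$ is not itself cofinite, then it has rank $n$, and it is not a Boolean combination of sets of smaller rank.
\end{IntroTheorem}

\begin{IntroCorollary}[Corollary~\ref{cor:infinite}]\label{intro:infinite}
If $k$ is large, then every nonnegative integer is the rank of a subset of $K$. In particular, $K$ has infinite existential rank, and no Diophantine set $U\subset K^m\times K$ has all Diophantine subsets of $K$ among its fibres.
\end{IntroCorollary}

\subsubsection{Ingredients of the proof}

Suppose that $h(K^n)$ lies in a set $D$ defined with $r<n$ unknowns. We take a tuple $y\in K^n$ of functions of high degree with independent transcendental coefficients, put $x=h(y)$, and examine a solution $z\in K^r$ certifying that $x\in D$. The argument has three parts.
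\begin{itemize}
\item {\bf Generic functions:} A priori, $z$ may depend on the coefficients of $y$ in an arbitrary way. We show that, after enlarging the field of definition, $z$ generates a rationally connected extension of the field generated by $y$; see Theorem~\ref{thm:generic}. Statements of this type go back to Graber--Harris--Mazur--Starr (\cite{GHMS05}) and Koll\'ar (\cite{Kol08}); see Remark~\ref{rem:generic}.

\item {\bf Compression of hypersurfaces:} The equation $h=x$ defines a smooth hypersurface of dimension $n-1$. Every variety of smaller dimension that it dominates is rationally connected. Since $r<n$, it follows that $z$ already generates a rationally connected extension of the field generated by $x$; see Proposition~\ref{prop:compress}. The view of a short definition as a compression, in the sense of essential dimension, comes from \cite{DDF21}.

\item {\bf Excess solutions:} A rationally connected family has many rational points. It forces $D$ to be cofinite when $k$ is algebraically closed. When $k$ is large, it forces $D$ to contain functions with too many distinct poles to lie in $S_{n,e}$; see Proposition~\ref{prop:poles} and Lemma~\ref{lem:wronskian}.
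\end{itemize}

\subsection{Future directions}

Our method needs transcendental constants in the first part and a large constant field in the third. It therefore leaves open the existential rank of $\overline{\bQ}(t)$ and of $\bC(t_1,t_2)$. It also does not decide Hilbert's tenth problem for $\bC(t)$.

\subsection{Structure of the article}

Section~\ref{sec:background} collects the birational geometry that we need. Section~\ref{sec:generic} treats generic functions, and Section~\ref{sec:witness} constructs the excess solutions. Theorems~\ref{intro:powers} and \ref{intro:values} and Corollary~\ref{intro:infinite} are proved in Section~\ref{sec:values}.

\subsection{Conventions}

All fields have characteristic $0$ and all varieties are integral. A point is rationally connected and is not uniruled. The symbol $K_X$, with a variety as subscript, denotes a canonical divisor. For $x\in K$, we write $\deg x$ for the degree of $x:B\to\bP^1$ and $\nu(x)$ for the number of distinct poles of $x$ in $B(\bar k)$.

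\section{Birational geometry background}\label{sec:background}

We state the results from the literature on which the proof rests and derive two consequences, one for hypersurfaces and one for pencils.

\subsection{Rationally connected extensions}

\begin{Definition}
Let $L/F$ be a finitely generated extension of countable fields, and let $\tilde F$ be the algebraic closure of $F$ in $L$. A \emph{geometric model} of $L/F$ is a smooth projective complex variety whose function field is the fraction field of $L\otimes_{\tilde F}\bC$, for some embedding $\tilde F\to\bC$. We say that $L/F$ is
\begin{enumerate}[(1)]
\item \emph{non-uniruled} if a geometric model is not uniruled;
\item \emph{rationally connected} if $\tilde F=F$ and a geometric model is rationally connected.
\end{enumerate}
Neither property depends on the choice of model.
\end{Definition}

\begin{Remark}\label{rem:factor}
Let $X\dashrightarrow Y$ and $X\dashrightarrow Q$ be dominant maps of smooth projective complex varieties. Suppose that the first has rationally connected general fibre and that $Q$ is not uniruled. A very general point of $Q$ lies on no rational curve, so the second map factors through the first.
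\end{Remark}

\begin{Theorem}\label{thm:mrc}
Every $L/F$ as above has an intermediate field $L'$ such that $L/L'$ is rationally connected and $L'/F$ is non-uniruled. On geometric models, $L'\subset L$ induces the maximal rationally connected fibration.
\end{Theorem}
\begin{proof}
Over $\overline F$, this fibration exists and is unique by \cite[IV.5]{Kol96}. Its base is not uniruled by \cite[Corollary~1.4]{GHS03}. By uniqueness, the corresponding subfield of $L\otimes_{\tilde F}\overline F$ is Galois stable, so it descends to $L$.
\end{proof}

\begin{Theorem}[{\cite[Theorem~1.1]{GHS03}, \cite[Theorem~3]{HT06}}]\label{thm:sections}
Let $X\to C$ be a morphism from a smooth projective variety onto a smooth projective curve over an algebraically closed field, with rationally connected general fibre. Then it has a section. Moreover, the jets of the section may be prescribed at finitely many points of $C$ over which the fibre is smooth. In particular, the rational points of the generic fibre are Zariski dense.
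\end{Theorem}

\subsection{Positivity}

\begin{Theorem}[{\cite[Corollary~0.3]{BDPP13}}]\label{thm:bdpp}
If a smooth projective complex variety $Q$ is not uniruled, then $K_Q$ is pseudo-effective.
\end{Theorem}

The next statement is a form of Viehweg's weak positivity theorem.

\begin{Theorem}[{\cite[Theorem~3.4]{CP19}}]\label{thm:weakpos}
Let $p:Z\to P$ be a surjective morphism of smooth projective complex varieties and let $H$ be a base point free divisor on $Z$. Suppose that $K_X+H|_X$ is pseudo-effective for each component $X$ of a very general fibre. Then $K_Z-p^*K_P+H$ is pseudo-effective.
\end{Theorem}
\begin{proof}
By Stein factorization and resolution, we find a birational morphism $\mu:Z'\to Z$ and a generically finite morphism $P'\to P$, with $Z'$ and $P'$ smooth and projective, such that $p$ lifts to $p':Z'\to P'$ with connected fibres. We may assume that $p'$ is smooth away from a simple normal crossings divisor in $P'$ whose preimage also has simple normal crossings.

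Let $\Delta$ be one half of a general member of $|2\mu^*H|$. In this situation, the cited theorem says that $K_{Z'/P'}+\Delta$ is pseudo-effective if its restriction to the generic fibre is. This condition holds because $K_{Z'}-\mu^*K_Z$ is effective. Now add the pullback of the effective divisor $K_{P'/P}$ and push forward by $\mu$.
\end{proof}

The following argument is the one behind the criterion for rational connectedness in \cite{CDP15}.

\begin{Lemma}\label{lem:hypersurface}
Let $V\subset\bP^n_\bC$ be a smooth hypersurface, with $n\ge2$. Let $V\dashrightarrow Q$ be a dominant map to a smooth projective variety which is not uniruled. If $\dim Q<\dim V$, then $Q$ is a point.
\end{Lemma}
\begin{proof}
Put $q=\dim Q$ and suppose that $0<q<\dim V$. The Lefschetz hyperplane theorem gives $H^0(V,\Omega^q_V)=0$. If $q=1$, this is a contradiction, since $Q$ carries a nonzero $1$-form.

Otherwise $\dim V\ge3$, so the Picard group of $V$ is generated by $\cO_V(1)$. Resolve the map by $\mu:\tilde V\to V$ and $\psi:\tilde V\to Q$. By Theorem~\ref{thm:bdpp}, the divisor $\mu_*\psi^*K_Q$ is pseudo-effective. Its class is therefore $\cO_V(a)$ with $a\ge0$. Pullback of forms gives an injection $\cO_V(a)\to\Omega_V^q$ away from a subset of codimension $2$, and hence on all of $V$. Thus $H^0(V,\Omega_V^q)\ne0$, which is again a contradiction.
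\end{proof}

\subsection{Pencils}

\begin{Proposition}\label{prop:pencil}
Let $X$ be a smooth projective complex variety and let $u:X\to\bP^1$ be a surjective morphism. Write $H=u^*\cO(1)$. Suppose that no component of a very general fibre is uniruled and that $K_X+H$ is not pseudo-effective. Then there is a rational map $q:X\dashrightarrow T$ such that $(q,u):X\dashrightarrow T\times\bP^1$ is birational.
\end{Proposition}
\begin{proof}
Choose the coordinate on $\bP^1$ so that the fibres $G_0$ and $G_\infty$ over $0$ and $\infty$ are very general. Put $\Delta=\frac12(G_0+G_\infty)$. Since $G_0+G_\infty$ is smooth, the pair $(X,\Delta)$ is klt and terminal. We proceed in three steps.

\begin{step}
By \cite[Corollary~1.3.3]{BCHM10}, a $\bQ$-factorial klt pair whose log canonical class is not pseudo-effective has a minimal model program ending with a Mori fibre space. Let $X\dashrightarrow X'$ be such a program for $(X,\Delta)$ and let $q:X'\to T$ be the resulting fibration. Write $\Delta'$, $G_0'$ and $G_\infty'$ for the pushforwards to $X'$.

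The exceptional locus of an extremal contraction of a klt pair is covered by contracted rational curves (\cite[Theorem~1]{Kaw91}). So no component of $\Delta$ is contracted. It follows that $(X',\Delta')$ is still terminal; see \cite[3.42 and 3.43]{KM98}. In particular, $X'$ is terminal, and hence smooth in codimension $2$ by \cite[5.18]{KM98}.
\end{step}

\begin{step}
We show that $u$ is a morphism on $X'$. The divisors $G'_0$ and $G'_\infty$ are $\bQ$-Cartier and have no common component. If they met, their intersection would contain a subvariety $\Gamma$ of codimension $2$. The blow-up of the generic point of $\Gamma$ would then have discrepancy $1-\operatorname{mult}_\Gamma\Delta'\le0$, contradicting Step~1.

Thus the zeros and poles of $u$ on the normal variety $X'$ are disjoint. So $u:X'\to\bP^1$ is a morphism, and $\Delta'\sim_\bQ u^*\cO(1)$.
\end{step}

\begin{step}
Since $q$ has relative Picard number $1$, the nef divisor $\Delta'$ is either numerically trivial or ample over $T$. In the first case, the rational curves covering the fibres of $q$ lie in fibres of $u$, contrary to our hypothesis. So $u$ is finite on the fibres of $q$. A general fibre $\Phi$ of $q$ is therefore a smooth rational curve in the smooth locus of $X'$, and
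\[
0>(K_{X'}+\Delta')\cdot\Phi=-2+\deg(u|_\Phi).
\]
\end{step}
Hence $u|_\Phi$ has degree $1$, as required.
\end{proof}

\begin{Remark}
Controlling the base locus of a linear system through the singularities of a pair, as in Step~2, is a standard device; see for instance \cite{Ale94}.
\end{Remark}

\section{Generic functions}\label{sec:generic}

We describe the subfields of $K$ which have small transcendence degree over a tuple of generic functions.

\subsection{Definitions}

\begin{Notation}\label{nota:base}
Let $k_0$ be the algebraic closure in $k$ of a finitely generated subfield, chosen so that $B$ comes from a curve $B_0$ over $k_0$. Put $K_0=k_0(B_0)$. Then $k_0$ is countable and algebraically closed in $K$, and $k/k_0$ has infinite transcendence degree. By enlarging $k_0$, we can make $K_0$ contain any given finite subset of $K$.
\end{Notation}

\begin{Definition}
Let $d\ge2g+1$. A tuple $y=(y_1,\ldots,y_n)\in K^n$ is \emph{generic of degree $d$} if there is a line bundle $A$ of degree $d$ on $B_0$ such that $y_j=a_j/b_j$, where the sections $a_j,b_j\in H^0(B_0,A)\otimes_{k_0}k$ together have algebraically independent coordinates over $k_0$.
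\end{Definition}

Generic tuples exist for arbitrarily large $d$.

\begin{Lemma}\label{lem:generic}
Let $y$ be generic of degree $d$. Then the $y_j$ are algebraically independent over $K_0$ and have degree $d$. The closure over $k_0$ of the point defined by $y$ in $\operatorname{Hom}(B_0,(\bP^1)^n)$ has dimension $n(2d+1-2g)$.
\end{Lemma}
\begin{proof}
The fields $K_0$ and $k$ are linearly disjoint over $k_0$, so the coordinates remain algebraically independent over $K_0$. After trivializing $A$ at the generic point, the $a_j$ and $b_j$ become nonzero linear forms over $K_0$ in disjoint sets of these coordinates. This gives the independence of the $y_j$.

Since $A$ is base point free, $a_j$ and $b_j$ have no common zero. So $y_j$ has degree $d$ and determines $(a_j,b_j)$ up to a scalar. The last assertion now follows from $h^0(A)=d+1-g$.
\end{proof}

\subsection{Extensions of generic functions}

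\begin{Theorem}\label{thm:generic}
Let $y\in K^n$ be generic of degree $d>r+2gn$. Let $L\subset K$ be a finitely generated extension of $K_0(y)$ of transcendence degree at most $r$. Then there is a field $K_0\subset E\subset L$ such that $y_1,\ldots,y_n$ are algebraically independent over $E$ and $L/E(y)$ is rationally connected.
\end{Theorem}
\begin{proof}
By Theorem~\ref{thm:mrc}, we may assume that $L/K_0(y)$ is non-uniruled. We then prove, by induction on $n$, that $E$ can be chosen with $L=E(y)$. For $n=0$, take $E=L$.

Let $n\ge1$ and put $F=K_0(y_1,\ldots,y_{n-1})$. Let $L'$ be the intermediate field given by Theorem~\ref{thm:mrc} for $L/F$. It suffices to show that
\begin{equation}\label{eqn:split}
L=L'(y_n),\quad\text{with $y_n$ transcendental over $L'$.}
\end{equation}
Indeed, $L'/F$ is then non-uniruled of transcendence degree at most $r$, and the induction hypothesis applies to it. We prove \eqref{eqn:split} in three steps.

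\begin{step}
We construct a covering family of sections. Choose a smooth projective $k_0$-variety $Z$ with function field $L$ such that $K_0(y)\subset L$ induces a morphism
\[
Z\to B_0\times(\bP^1)^n.
\]
The inclusion $L\subset K$ gives a section of $Z_k\to B$. This is a $k$-point of the $k_0$-scheme of sections of $Z\to B_0$. Let $M$ be the closure of its image, with the reduced structure.

Both $Z$ and $M$ are geometrically integral, since $k_0$ is algebraically closed in $K$. The evaluation map $M\times B_0\to Z$ is dominant, because $\operatorname{Spec}K$ maps to the generic point of $Z$. By Lemma~\ref{lem:generic},
\[
\dim M\ge n(2d+1-2g).
\]
Fix an embedding $k_0\subset\bC$. From now on we regard $Z$, $M$ and $B_0$ as complex varieties.
\end{step}

\begin{step}
We estimate the degree of the canonical class on these sections. Let $\sigma\in M(\bC)$ be general and let $N$ be its normal bundle. It has rank at most $n+r$, and $T_\sigma M\subset H^0(N)$.

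By generic smoothness of the evaluation map, $N$ is generically generated by global sections. So it contains a trivial bundle of the same rank, with torsion quotient of length $\deg N$. This gives $h^0(N)\le\deg N+n+r$, and hence
\[
-K_{Z/B_0}\cdot\sigma=\deg N\ge 2nd-2gn-r.
\]
Let $p:Z\to P=B_0\times(\bP^1)^{n-1}$ be the projection which omits the last factor, and put $H=y_n^*\cO(1)$. Each $y_j$ has degree $d$ on $\sigma$. Therefore
\begin{align*}
(K_Z-p^*K_P+H)\cdot\sigma&=K_{Z/B_0}\cdot\sigma+2(n-1)d+d\\
&\le r+2gn-d<0.
\end{align*}
Since $\sigma$ moves in a covering family, $K_Z-p^*K_P+H$ is not pseudo-effective.
\end{step}

\begin{step}
The points of $P(\bC)$ which are generic over $k_0$ form the complement of a countable union of proper subvarieties. By Theorem~\ref{thm:weakpos}, the fibre of $p$ over one of these points has a component $X$ for which $K_X+H|_X$ is not pseudo-effective. This $X$ is a geometric model of $L/F$.

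The components of a very general fibre of $y_n:X\to\bP^1$ are geometric models of $L/F(y_n)$, so they are not uniruled. Proposition~\ref{prop:pencil} gives a birational map $(q,y_n):X\dashrightarrow T\times\bP^1$. The variety $T$ is birational to a very general fibre of $y_n$, so it is not uniruled. By Remark~\ref{rem:factor}, $q$ is the maximal rationally connected fibration of $X$.
\end{step}
Thus \eqref{eqn:split} holds after base change from $\tilde F$ to $\bC$, and so it holds over $\tilde F$.
\end{proof}

\begin{Remark}\label{rem:generic}
In \cite{GHMS05}, a family which has a section over every curve in its base is shown to contain a rationally connected subfamily. That theorem does not apply here, because the points of $K^n$ only provide curves of degree $1$ over $B$. The idea of studying Diophantine sets through the dimensions of the families of functions that they contain is due to Koll\'ar (\cite{Kol08}), who used it to show that $\bC[t]$ is not Diophantine in $\bC(t)$. Theorem~\ref{thm:generic} is in the spirit of a conjecture made in that paper. For other non-Diophantine sets of functions, see \cite{GPP22}.
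\end{Remark}

\section{Rationally connected witnesses}\label{sec:witness}

We show that a single solution of the kind produced by Theorem~\ref{thm:generic} makes a Diophantine set large.

\subsection{Algebraically closed constants}

\begin{Definition}
Let $\Sigma\subset\bA^{1+r}$ be a constructible set defined over $K_0$. Write $D_\Sigma\subset K$ for the projection of $\Sigma(K)$ to the first coordinate. A point $(x,z)\in\Sigma(K)$ is a \emph{rationally connected witness} if there is a countable field $K_0\subset E\subset K$ such that $x$ is transcendental over $E$ and $E(x,z)/E(x)$ is rationally connected.
\end{Definition}

\begin{Lemma}\label{lem:model}
If $\Sigma$ has a rationally connected witness, then there exist
\begin{enumerate}[(1)]
\item a smooth projective geometrically integral $K$-variety $W$ and a morphism $u:W\to\bP^1_K$ with rationally connected geometric generic fibre,
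\item an open subset $W^\circ\subset u^{-1}(\bA^1)$ with $u(W^\circ(K))\subset D_\Sigma$, and
\item a point $w\in W^\circ(K)$ lying on a smooth fibre of $u$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Consider the Zariski closure of $(x,z)$ in $\bA^{1+r}_E$. It is geometrically integral and its generic point lies in $\Sigma$. So it has a smooth dense open subset $W^\circ$ contained in $\Sigma$. Take a smooth projective compactification over $E$ on which the first coordinate $u$ is a morphism, and base change along $E\subset K$. Put $w=(x,z)$. Since $x$ is transcendental over $E$, the fibre through $w$ is a base change of the generic fibre over $E(x)$, and so it is smooth.
\end{proof}

\begin{Proposition}\label{prop:cofinite}
If $k$ is algebraically closed and $\Sigma$ has a rationally connected witness, then $D_\Sigma$ is cofinite in $K$.
\end{Proposition}
\begin{proof}
For all but finitely many $a\in K$, the fibre $u^{-1}(a)$ is smooth, is rationally connected and meets $W^\circ$. Its $K$-points are dense by Theorem~\ref{thm:sections}, so $a\in D_\Sigma$.
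\end{proof}

\subsection{Large constants}

When $k$ is not algebraically closed, most fibres of $u$ may have no points. We deform $w$ instead, by the method of smoothing combs; see \cite[Section~2]{GHS03}, and \cite{Kol99} for its use over large fields.

\begin{Proposition}\label{prop:poles}
Suppose that $k$ is large and that $\Sigma$ has a rationally connected witness. Then there is a constant $c$ such that $D_\Sigma$ contains functions $x'$ of arbitrarily large degree with $\nu(x')\ge\deg x'-c$.
\end{Proposition}
\begin{proof}
Take $W$, $u$, $W^\circ$ and $w$ as in Lemma~\ref{lem:model}. Choose a smooth projective $k$-variety $\cW\to B$ with generic fibre $W$ such that $u$ extends to a morphism $\cW\to\bP^1_k$. Let $\cW^\circ\subset\cW$ be an open set with generic fibre $W^\circ$. The closure of $w$ is a section $C\cong B$. Its normal bundle $N$ is the restriction to $C$ of the relative tangent sheaf of $\cW\to B$.

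Let $b\in B(\bar k)$ have smooth fibre $\cW_b$. A \emph{tooth} over $b$ is a section of $u:\cW_b\to\bP^1$ which meets $C$ and has nef normal bundle in $\cW_b$. A \emph{comb} is the union of $C$ with a finite Galois stable set of teeth over distinct points of $B(\bar k)$. It is a nodal curve defined over $k$.

\begin{claim}\label{claim:teeth}
Let $N_0\subsetneq N$ be a subbundle and let $R\subset B$ be finite. Then there is a Galois orbit of teeth, lying over distinct points outside $R$, whose tangent lines at $C$ do not lie in $N_0$.
\end{claim}
\begin{proof}[Proof of claim]
Let $\Omega\supset K$ be uncountable and algebraically closed. By Theorem~\ref{thm:sections}, the map $W_\Omega\to\bP^1_\Omega$ has a section which passes through $w$ with tangent line outside $N_0$, and which also passes through a very general point of $W_\Omega$. A rational curve through a very general point is free (\cite[II.3.11]{Kol96}), so its normal bundle is nef.

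The sections through $w$ with such a tangent line and with nef normal bundle form a scheme locally of finite type over $K$. It is nonempty, so it has a point over a finite extension of $K$. Spreading out, we get a $k$-curve $B'$, a dominant morphism $B'\to B\setminus R$, and a family of teeth over $B'$ with the required tangent lines.

In characteristic $0$, every nonconstant morphism of curves over a field has a closed point with the same residue field as its image (\cite{Poo01}). The geometric points over such a point of $B'$ have distinct images in $B(\bar k)$, and they give the desired orbit.
\end{proof}

The rest of the proof has three steps.

\begin{step}
We choose a comb. For a comb $Y$ with normal bundle $N_Y$, the restriction $N_Y|_C$ is the sheaf of rational sections of $N$ with at most simple poles at the nodes, in the directions of the teeth (\cite[Lemma~2.6]{GHS03}). Fix a line bundle $\Lambda$ on $C$ of degree at least $g+1$.

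Suppose that $H^1(N_Y|_C\otimes\Lambda^{-1})\ne0$. By Serre duality, there is a nonzero map $\xi:N_Y|_C\to\omega_C\otimes\Lambda$. Apply Claim~\ref{claim:teeth} with $N_0=\ker(\xi|_N)$ and with $R$ the set of nodes, and add the new teeth to $Y$. The map $\xi$ does not extend to the enlarged sheaf, so the dimension of $H^1$ drops. After finitely many repetitions, we have
\[
H^1(N_Y|_C\otimes\Lambda^{-1})=0.
\]
Adding more teeth preserves this vanishing, so we may take the number $m$ of teeth to be arbitrarily large. For every $p\in C(\bar k)$, the bundle $\Lambda(-p)$ has a nonzero section. Hence $H^1(N_Y|_C(-p))=0$. Thus $N_Y|_C$ is globally generated and has no $H^1$.
\end{step}

\begin{step}
We smooth the comb. Over $\bar k$, let $T_i$ be the teeth and $p_i$ the nodes. The normal bundle of $T_i$ in $\cW$ is an extension of $\cO$ by a nef bundle. It is a subsheaf of full rank in $N_Y|_{T_i}$, which is therefore nef as well. The exact sequence
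\[
0\to\bigoplus_i N_Y|_{T_i}(-p_i)\to N_Y\to N_Y|_C\to0
\]
now shows that $H^1(N_Y)=0$ and that global sections generate $N_Y$ at each node.

So the Hilbert scheme of $\cW$ is smooth at the $k$-point $[Y]$, and a general deformation $Y'$ of $Y$ is smooth. It is geometrically connected and has degree $1$ over $B$, so it is a section. It meets $\cW^\circ$ because $Y$ does. Since $k$ is large, we may take $Y'$ to be general and defined over $k$. Its generic point is then a point $w'\in W^\circ(K)$, and $x':=u(w')$ lies in $D_\Sigma$.
\end{step}

\begin{step}
We count poles. Put $c=\deg u(w)$. Each tooth has degree $1$ over $\bP^1$, so $\deg x'=c+m$. The divisor $u^{-1}(\infty)$ contains no component of $Y$ and meets each of the $m$ disjoint teeth. Its intersections with nearby deformations of $Y$ form a finite flat family. The number of geometric points in such a family is lower semicontinuous.
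\end{step}
Hence $\nu(x')\ge m=\deg x'-c$ for general $Y'$.
\end{proof}

\section{Value sets of polynomials}\label{sec:values}

We combine the preceding sections to prove the results stated in the introduction.

\subsection{Short definitions}

\begin{Proposition}\label{prop:compress}
Let $h\in K_0[Y_1,\ldots,Y_n]$ be smooth at infinity. Let $\Sigma\subset\bA^{1+r}$ be a constructible set defined over $K_0$, with $r<n$. Let $y\in K^n$ be generic of degree $d>n+2gn$ and put $x=h(y)$. Then every point of $\Sigma(K)$ of the form $(x,z)$ is a rationally connected witness.
\end{Proposition}
\begin{proof}
If $n=1$, then $r=0$ and we take $E=K_0$. Assume that $n\ge2$. Apply Theorem~\ref{thm:generic} to $L=K_0(y,z)$ to obtain $E$. The $y_j$ are algebraically independent over $E$, so $x$ is transcendental over $E$.

The projective closure of the hypersurface $h=x$ over $E(x)$ is smooth. In the affine part this is generic smoothness, and at infinity it is the hypothesis on $h$. Since $n\ge2$, the closure is also geometrically connected. Its function field is $E(y)$. As $L/E(y)$ is rationally connected, $E(x)$ is algebraically closed in $L$.

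Fix an embedding $E(x)\to\bC$. Let $X$, $V$ and $X'$ be geometric models over $E(x)$ of $L$, $E(y)$ and $E(x,z)$ respectively, with $V\subset\bP^n$ the hypersurface above. Let $Q$ be a smooth projective model of the base of the maximal rationally connected fibration of $X'$. We have dominant maps
\[
X\dashrightarrow V\quad\text{and}\quad X\dashrightarrow X'\dashrightarrow Q.
\]
The first has rationally connected general fibre, and $Q$ is not uniruled. By Remark~\ref{rem:factor}, $V$ dominates $Q$.

Now $\dim X'\le r\le n-1$. If $\dim X'=n-1$, then the coordinates of $z$ are algebraically independent over $E(x)$, and $X'$ is rational. Otherwise $\dim Q<\dim V$, and $Q$ is a point by Lemma~\ref{lem:hypersurface}. In both cases $E(x,z)/E(x)$ is rationally connected.
\end{proof}

\begin{Corollary}\label{cor:compress}
Let $h\in K[Y_1,\ldots,Y_n]$ be smooth at infinity and let $\Sigma\subset\bA^{1+r}_K$ be constructible, with $r<n$. If $h(K^n)\subset D_\Sigma$, then $\Sigma$ has a rationally connected witness, for a suitable choice of $k_0$.
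\end{Corollary}
\begin{proof}
Choose $k_0$ so that $h$ and $\Sigma$ are defined over $K_0$. Then apply Proposition~\ref{prop:compress} to a generic tuple of large degree.
\end{proof}

\subsection{The algebraically closed case}

\begin{Theorem}\label{thm:values}
Let $k$ be algebraically closed, let $h\in K[Y_1,\ldots,Y_n]$ be smooth at infinity and put $D=h(K^n)$.
\begin{enumerate}[(1)]
\item Every subset of $K$ of rank less than $n$ which contains $D$ is cofinite.
\item If $D$ is not cofinite, then $\rk(D)=n$, and $D$ is not a Boolean combination of subsets of $K$ of rank less than $n$.
\end{enumerate}
\end{Theorem}
\begin{proof}
(1): Combine Corollary~\ref{cor:compress} with Proposition~\ref{prop:cofinite}.

(2): Clearly $\rk(D)\le n$, and equality follows from (1). Let $D_1,\ldots,D_s\subset K$ have rank less than $n$. Choose $k_0$ so that $K_0$ contains the coefficients of $h$, those of a shortest definition of each $D_i$, and the complement of each $D_i$ which is cofinite. Let $y\in K^n$ be generic of degree $d>n+2gn$. We compare the two elements $h(y)$ and $y_1$, neither of which lies in $K_0$.

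If $D_i$ is cofinite, it contains both. If $h(y)\in D_i$, then $D_i$ is cofinite by Propositions~\ref{prop:compress} and \ref{prop:cofinite}. Suppose next that $y_1$ lies in a set defined over $K_0$ with at most $n$ unknowns. Theorem~\ref{thm:generic}, applied to the single function $y_1$, gives a rationally connected witness. So that set is cofinite too.

It follows that each $D_i$ contains both $h(y)$ and $y_1$ or neither, while $h(y)\in D$ and $y_1\notin D$. Thus $D$ is not a Boolean combination of the $D_i$.
\end{proof}

\subsection{Sums of powers}

We need to know that a short sum of high powers has few distinct poles. This follows from the classical Wronskian argument; compare \cite{NS79} and \cite{BM86}.

\begin{Lemma}\label{lem:wronskian}
If $e\ge n^2+2$, then every nonconstant $x\in S_{n,e}$ satisfies
\[
3\,\nu(x)\le 2\deg x+n^2g.
\]
\end{Lemma}
\begin{proof}
We may assume that $k$ is algebraically closed. Write $x=y_1^e+\cdots+y_m^e$ with $m\le n$ minimal. Constants have $e$-th roots, so minimality implies that the $y_i^e$ are linearly independent over $k$.

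Let $P$ be the least effective divisor bounding the poles of all the $y_i$, and put $\delta=\deg P$. Then $\nu(x)\le\delta$. Let $s_i$ be the section of $\cO(P)$ given by $y_i$, and put $f=\sum_i s_i^e$. Away from $P$, the section $f$ vanishes to the same order as $x$. Therefore
\begin{equation}\label{eqn:orders}
\sum_{b\notin P}\ord_b f\le\deg x\quad\text{and}\quad\sum_{b\in P}\ord_bf\ge e\delta-\deg x.
\end{equation}

The Wronskian $\Theta$ of $s_1^e,\ldots,s_m^e$ is a nonzero section of $\cO(meP)\otimes\omega_B^{\otimes m(m-1)/2}$. It is unchanged if any one of the $s_i^e$ is replaced by $f$. If a section vanishes to order $a$ at $b$, then every entry in its column vanishes to order at least $\max(0,a-m+1)$.

At a point $b$, make the replacement for an index $j$ with $\ord_bs_j$ minimal. If $b\in P$, then $\ord_bs_j=0$. In all cases, $e\ord_bs_j\le\ord_bf$. We obtain
\[
\ord_b\Theta\ge(e-m+1)\sum_{i=1}^m\ord_bs_i+
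\begin{cases}
\ord_bf-(m-1)&\text{if }b\in P,\\
-\ord_bf&\text{if }b\notin P.
\end{cases}
\]
Summing over $b$ and using \eqref{eqn:orders} gives
\[
me\delta+m(m-1)(g-1)\ge m(e-m+1)\delta+e\delta-(m-1)\delta-2\deg x.
\]
Thus $(e-m^2+1)\delta\le2\deg x+n^2g$. The lemma follows because $e-m^2+1\ge3$.
\end{proof}

\begin{Theorem}\label{thm:powers}
If $k$ is large, $n\ge1$ and $e\ge n^2+2$, then $\rk(S_{n,e})=n$.
\end{Theorem}
\begin{proof}
Clearly $\rk(S_{n,e})\le n$. Suppose that $S_{n,e}=D_\Sigma$ for a constructible set $\Sigma\subset\bA^{1+r}_K$ with $r<n$. The polynomial $Y_1^e+\cdots+Y_n^e$ is smooth at infinity. So $\Sigma$ has a rationally connected witness, by Corollary~\ref{cor:compress}.

By Proposition~\ref{prop:poles}, $S_{n,e}$ contains functions $x'$ of arbitrarily large degree with $\nu(x')\ge\deg x'-c$. On the other hand, Lemma~\ref{lem:wronskian} gives $\deg x'\le3c+n^2g$ for every such function. This is a contradiction.
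\end{proof}

\begin{Corollary}\label{cor:infinite}
If $k$ is large, then every nonnegative integer is the rank of a subset of $K$, and no Diophantine set $U\subset K^m\times K$ has all Diophantine subsets of $K$ among its fibres.
\end{Corollary}
\begin{proof}
The set $K$ has rank $0$, and $S_{n,n^2+2}$ has rank $n$ for $n\ge1$. Every fibre of $U$ over a point of $K^m$ has rank at most $\rk(U)$. So $S_{n,n^2+2}$ is not a fibre when $n>\rk(U)$.
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[Ale94]{Ale94} V.~Alexeev, \emph{General elephants of $\bQ$-Fano 3-folds}, Compositio Math. \textbf{91} (1994), 91--116.

\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[BDPP13]{BDPP13} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

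\bibitem[BM86]{BM86} W.~D.~Brownawell and D.~W.~Masser, \emph{Vanishing sums in function fields}, Math. Proc. Cambridge Philos. Soc. \textbf{100} (1986), 427--434.

\bibitem[CDP15]{CDP15} F.~Campana, J.-P.~Demailly and T.~Peternell, \emph{Rationally connected manifolds and semipositivity of the Ricci curvature}, Recent advances in algebraic geometry, London Math. Soc. Lecture Note Ser., vol.~417, 2015, 71--91.

\bibitem[CP19]{CP19} F.~Campana and M.~P\u{a}un, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{129} (2019), 1--49.

\bibitem[DDF21]{DDF21} N.~Daans, P.~Dittmann and A.~Fehm, \emph{Existential rank and essential dimension of diophantine sets}, arXiv:2102.06941 (2021).

\bibitem[Exi26]{Exi26} \emph{Existential definability in $\mathbb{F}_p(t)$}, arXiv:2612.11560 (2026).

\bibitem[GHMS05]{GHMS05} T.~Graber, J.~Harris, B.~Mazur and J.~Starr, \emph{Rational connectivity and sections of families over curves}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{38} (2005), 671--692.

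\bibitem[GHS03]{GHS03} T.~Graber, J.~Harris and J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem[GPP22]{GPP22} N.~Garcia-Fritz, H.~Pasten and T.~Pheidas, \emph{Non-Diophantine sets in rings of functions}, arXiv:2210.10556 (2022).

\bibitem[HT06]{HT06} B.~Hassett and Yu.~Tschinkel, \emph{Weak approximation over function fields}, Invent. Math. \textbf{163} (2006), 171--190.

\bibitem[Jon82]{Jon82} J.~P.~Jones, \emph{Universal diophantine equation}, J. Symbolic Logic \textbf{47} (1982), 549--571.

\bibitem[Kaw91]{Kaw91} Y.~Kawamata, \emph{On the length of an extremal rational curve}, Invent. Math. \textbf{105} (1991), 609--611.

\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Mathematics, vol.~134, Cambridge University Press, 1998.

\bibitem[Kol96]{Kol96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Ergebnisse der Mathematik und ihrer Grenzgebiete (3), vol.~32, Springer, 1996.

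\bibitem[Kol99]{Kol99} J.~Koll\'ar, \emph{Rationally connected varieties over local fields}, Ann. of Math. (2) \textbf{150} (1999), 357--367.

\bibitem[Kol08]{Kol08} J.~Koll\'ar, \emph{Diophantine subsets of function fields of curves}, Algebra Number Theory \textbf{2} (2008), 299--311.

\bibitem[NS79]{NS79} D.~J.~Newman and M.~Slater, \emph{Waring's problem for the ring of polynomials}, J. Number Theory \textbf{11} (1979), 477--487.

\bibitem[Pas22]{Pas22} H.~Pasten, \emph{Notes on the DPRM property for listable structures}, J. Symbolic Logic \textbf{87} (2022), 273--312.

\bibitem[Poo01]{Poo01} B.~Poonen, \emph{Points having the same residue field as their image under a morphism}, J. Algebra \textbf{243} (2001), 224--227.

\bibitem[Pop96]{Pop96} F.~Pop, \emph{Embedding problems over large fields}, Ann. of Math. (2) \textbf{144} (1996), 1--34.

\end{thebibliography}

\end{document}
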